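# The optimal modulus of continuity in the two-phase Stefan problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal interior modulus of continuity of the temperature in the two-phase Stefan problem. For linear diffusion in dimension $n\ge3$ it is $|\log r|^{-2/(n-2)}$. We also determine it for diffusion of $p$-Laplace type with measurable coefficients, for every $\frac{2n}{n+1}\le p\le n$. For $1<p<\frac{2n}{n+1}$ we give an explicit bounded solution with discontinuous temperature.

## 1. Results

Let $n\ge2$, $1<p\le n$ and $\nu>0$. Let $H$ be the Heaviside graph, with $H(0)=[0,1]$. We study
$$\partial_t(u+\nu\chi)=\operatorname{div}F,\qquad \chi\in H(u),\tag{1}$$
$$F\cdot Du\ge C_0|Du|^p,\qquad |F|\le C_1|Du|^{p-1}.\tag{2}$$
A *solution* is a bounded function $u$ with $Du\in L^p_{\rm loc}$, together with measurable $\chi$ and $F$, such that (1) holds in distributions and (2) holds a.e. The *model equation* has $F=|Du|^{p-2}Du$. For $p=2$ it is the classical two-phase Stefan problem with latent heat $\nu$.

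The *data* are $n,p,C_0,C_1$. Unless stated otherwise, constants depend only on the data. Put
$$p_*=\frac{2n}{n+1},\qquad a=\frac{n-p}{p-1},\qquad \sigma=\frac na-1=\frac{n(p-2)+p}{n-p}\quad(p<n).$$

### Previous results

For $p=2$, continuity of $u$ is due to Caffarelli–Evans [CE], DiBenedetto [D1], Sacks [S] and Ziemer [Zi]. Urbano [U] treated $p>2$. For the *one-phase* problem with the Laplacian and $n\ge3$, Caffarelli and Friedman [CF] obtained the modulus $|\log r|^{-\beta}$ for every $\beta<2/(n-2)$.

For two phases and $2\le p<n$, Baroni, Kuusi and Urbano [BKU] obtained $|\log r|^{-p/(n+p)}$ and conjectured that their modulus is optimal. Better moduli were later found for $p=n=2$ by Liao [L1], and for $p=n\ge3$ and $p>n$ by Gianazza, Liao and Urbano [GLU]. For $p>n$, solutions are Hölder continuous. The case $p<n$ was not improved in [GLU].

For $p_*<p<2$, Liao [L2] proved a logarithmic modulus. Earlier work on $p<2$ is in [HU, Li].

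The table compares the best results known to me with those proved here, writing $s=|\log r|$.

| Range | Best previous modulus | Optimal modulus $\Omega(s)$ |
|---|---|---|
| $1<p<p_*$ | none | continuity fails |
| $p=p_*$ | none | $1/\log s$ |
| $p_*<p<2$ | $s^{-\beta}$ for some $\beta>0$ [L2] | $s^{-\sigma}$ |
| $2\le p<n$ | $s^{-p/(n+p)}$ [BKU] | $s^{-\sigma}$ |
| $p=n$ | $\exp(-cs^{1/n})$ [L1, GLU] | $\exp(-c\sqrt s)$ |

### New results

Let $Q_r=B_r\times(-r^p,r^p)$, and let $\Omega$ be as in the table.

**Theorem 1.** Let $p_*\le p\le n$, and let $u$ be a solution in $Q_R$ with $\operatorname{osc}u\le M$. Then $u$ has a continuous representative, and
$$\operatorname*{osc}_{Q_r}u\le C\,\Omega\big(\log(R/r)\big)\qquad(0<r\le R/8).$$
Here $C$ depends on the data, $\nu$ and $M$.

**Theorem 2.** Let $p_*\le p\le n$. The model equation has a nonnegative radial solution in $B_1\times(0,\infty)$ such that, for some $t_*>0$ and $c'>0$,
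$$u(0,t_*)=0,\qquad u(x,t_*)\ge c'\,\Omega\big(\log(1/|x|)\big)\quad\text{for all small }x\ne0.$$
When $p=n$, the constant inside the exponential may differ from that in Theorem 1.

**Theorem 3.** Let $1<p<p_*$ and $q=p/(2-p)$, so that $q<n$. Put $k=(2-p)(n-q)q^{p-1}$. Then
$$u(x,t)=\left(\frac{\nu(n-q)}{q}-\Big(\frac{k\max\{-t,0\}}{|x|^p}\Big)^{\frac1{2-p}}\right)_+$$
is a bounded solution of the model equation in $\mathbb R^{n+1}$. It is essentially discontinuous at the origin.

For the classical problem in $\mathbb R^3$, Theorem 1 raises the exponent $2/5$ of [BKU] to the optimal value $2$. It also reaches the endpoint excluded in [CF]. Theorem 3 shows that no continuity theorem can hold throughout $1<p<2$.

Two special cases are not claimed as new. Theorem 1 for $p=n=2$ is in [L1]. For $p=2$, Theorem 2 corresponds to the known radial melting rates [HV, HR, Zh, KW].

### Method

Our argument resembles the scheme that Araújo, Maia and Urbano [AMU] use for the inhomogeneous porous medium equation. They choose intrinsic cylinders in which the rescaled source stays small, obtain a one-step improvement from the homogeneous equation, and iterate. The borderline choice of cylinders determines the exponent.

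Here the analogue of the source is $-\nu\partial_t\chi$. Heuristically, an ice ball of radius $\rho$ in water at temperature $\omega$ lowers the temperature at distance $r$ by $\delta\omega$, where $\delta=(\rho/r)^a$. Its latent heat $\nu\rho^n$ is small compared with the heat deficit $\delta\omega r^n$ exactly when $\delta^\sigma\ll\omega/\nu$. We therefore use cylinders of height $(\delta\omega)^{2-p}r^p$ with $\delta\approx(\omega/\nu)^{1/\sigma}$.

The gain $\delta$ tends to zero along the iteration, so where [AMU] use a compactness lemma we need a quantitative one, Lemma 2. Time slices and capacity were already used in [L1, GLU]. The sharp dependence comes from selecting a new initial slice at every step of the De Giorgi iteration.

## 2. Preliminaries

Write $E=u+\nu\chi$. Then $u=\Theta(E)$, where $\Theta$ is nondecreasing and $1$-Lipschitz. The following chain rule is standard in spirit (compare [AL]). It lets us work without assuming that $u$ is a limit of regularised solutions.

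**Lemma 1.** Let $\eta$ be Lipschitz and $B'=\eta\circ\Theta$. For every compactly supported Lipschitz $\zeta$,
$$\iint B(E)\,\zeta_t=\iint F\cdot D(\eta(u)\zeta).\tag{3}$$
Moreover, $t\mapsto u(t)$ is continuous in $L^2_{\rm loc}$.

*Proof.* By linearity, assume that $\eta$ is nondecreasing and $\zeta\ge0$. Put $E_h(t)=E(t+h)$. Then $(E_h-E)/h$ is the divergence of a time average of $F$. Convexity gives
$$B(E_h)-B(E)\ge\eta(u)(E_h-E).$$
Multiply by $\zeta/h$ and integrate. The limits $h\to0^+$ and $h\to0^-$ give opposite inequalities, hence (3).

Now choose the representative of $E$ that is weakly continuous in time, and set $u(t)=\Theta(E(t))$ for every $t$. Take $\eta=\mathrm{id}$, $\zeta=\zeta(x)\ge0$ and $J(t)=\int B(E(t))\zeta$. By (3), $J$ agrees a.e. with a continuous function $\tilde J$. Lower semicontinuity gives $J\le\tilde J$.

Given $s$, choose $t_k\to s$ with $J(t_k)=\tilde J(t_k)$ and $|t_k-s|\,\|D(u(t_k)\zeta)\|_p^p\to0$. Then
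$$J(t_k)-J(s)\le\int u(t_k)(E(t_k)-E(s))\zeta\le C|t_k-s|^{1/p}\|D(u(t_k)\zeta)\|_p\to0,$$
with $C$ depending on $\|F\|_{p'}$. Thus $J=\tilde J$. Since $B'$ is monotone and $1$-Lipschitz,
$$\tfrac12\int|u(t)-u(s)|^2\zeta\le J(t)-J(s)-\int u(s)(E(t)-E(s))\zeta\to0\quad(t\to s).\qquad\square$$

### Normalised solutions

A *normalised solution* is a function $0\le v\le4$ satisfying
$$\partial_tE=\operatorname{div}F,\qquad E=v+\Lambda\chi,\qquad \chi\in H(v-v_*),$$
where $\Lambda>0$, $v_*\ge1$, and (2) holds with $Dv$. We always write $z=\min\{v,1\}$. Note that
$$v\le E\le(4+\Lambda)z.$$
Lemma 1 has three consequences.

**(a)** Take $\eta(v)=(v-k)_+$ with $k\ge0$, and $B(0)=0$. Then $\frac12(v-k)_+^2\le B(E)\le4E\,1_{\{v>k\}}$. For a cutoff $\zeta(x)$ and a.e. $t_1$, Young's inequality gives
$$\begin{aligned}\sup_{t_1<t<t_2}\int(v-k)_+^2\zeta^p&+\int_{t_1}^{t_2}\!\!\int|D(v-k)_+|^p\zeta^p\\&\le C\int_{t_1}^{t_2}\!\!\int(v-k)_+^p|D\zeta|^p+C\int_{\{v(t_1)>k\}}E(t_1)\zeta^p.\end{aligned}\tag{4}$$

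**(b)** Let $\psi$ be Lipschitz and nonincreasing on $[0,1]$ with $\psi(1)=0$, and let $\Psi(z)=\int_0^z\psi$. For $\eta(v)=\psi(z)$ we have $B(E)=\Psi(z)$, with no latent heat term. If $\zeta(x,t)\ge0$ vanishes laterally and at $t_2$, then
$$\begin{aligned}\int\Psi(z)\zeta^p\Big|_{t_1}&+\int_{t_1}^{t_2}\!\!\int|\psi'(z)||Dz|^p\zeta^p\\&\le C\int_{t_1}^{t_2}\!\!\int\Big(\psi(z)|Dz|^{p-1}\zeta^{p-1}|D\zeta|+\Psi(z)|\partial_t\zeta^p|\Big).\end{aligned}\tag{5}$$

**(c)** For $0<k\le1$, take $\eta(v)=\min\{1,(k-v)_+/\epsilon\}$ and let $\epsilon\to0$. This gives
$$\partial_t\min\{v,k\}\ge\operatorname{div}\big(F1_{\{v<k\}}\big).$$

The truncations in (c) are supersolutions of a monotone equation of $p$-Laplace type. Indeed, where $Dv\ne0$, put $\xi=Dv/|Dv|$, $f=F/|Dv|^{p-1}$ and
$$S=I-\xi\otimes\xi+\frac{f\otimes f}{f\cdot\xi},\qquad \mathbf A(x,t,X)=(f\cdot\xi)^{\frac{2-p}2}(SX\cdot X)^{\frac{p-2}2}SX.$$
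Elsewhere put $\mathbf A=|X|^{p-2}X$. By (2), $S$ is uniformly positive definite and bounded. Thus $\mathbf A$ is strictly monotone, has $p$-growth with constants depending on the data, and satisfies $\mathbf A(x,t,Dv)=F$.

### Known results without latent heat

We use the following facts about $w_t=\operatorname{div}\mathbf A(x,t,Dw)$. Here $K_\rho=(-\rho,\rho)^n$.

**(W1) Weak Harnack inequality for $p>p_*$, $p\neq2$.** See [K] and [DGV, Ch. 5, §7] for $p>2$, and [GLL] for $p<2$. There are $c_*,c,L>0$ with the following property. If $w\ge0$ is a bounded supersolution near $\overline{B_L}\times[s,s+Lm^{2-p}]$, and $m>0$ is the mean of $w(s)$ over $K_8$, then
$$w(\cdot,s+c_*m^{2-p})\ge cm\quad\text{in }K_8.$$

**(W2) Weak Harnack inequality for $p=2$** [T]. Let $q<1+2/n$. The $L^q$ norm of a nonnegative supersolution on an interior cylinder is at most $C$ times its essential infimum on a strictly later interior cylinder. The constant also depends on $q$ and the geometry.

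**(W3) The singular range $1<p<2$.** See [DGV, Ch. 4, §5 and Appendix A] and [D2, Ch. IV].

1. If $w\ge0$ is a supersolution and $w(s)\ge k$ on $y+K_\rho$, then $w(s+ck^{2-p}\rho^p)\ge c'k$ on $y+K_{2\rho}$, where $c,c'\in(0,1)$. The domain must contain $y+K_{16\rho}$ during this time.
2. A nonnegative solution in $K_8\times[s,t]$ satisfies $\int_{K_1}w(s)\le C\int_{K_2}w(t)+C(t-s)^{1/(2-p)}$.
3. A solution $0\le w\le1$ in $K_8\times(s,s+2\ell)$, with $\ell\le1$, satisfies $[w(s+\ell)]_{C^\alpha(K_3)}\le C\ell^{-\alpha/p}$ for some $\alpha>0$ depending on the data.

## 3. Two De Giorgi lemmas

Let $v$ be a normalised solution in $B_3\times(-8T,T)$, with $T>0$. Put $b=2^{3p+2}$.

**Lemma 2 (melting).** Let $g=(z-\frac12)_+$, and suppose
$$\sup_{-8T<t<-5T}\int_{B_3}g^2+\int_{-8T}^{-5T}\|g\|^p_{W^{1,p}(B_3)}\,dt\le Y.\tag{6}$$
There is $c>0$ such that, if $Y\le c$ and
$$\begin{cases}(1+\Lambda)(Y/T)^{n/(n-p)}\le cY,&p<n,\\ (1+\Lambda)\exp\big(-c(T/Y)^{1/(n-1)}\big)\le cY,&p=n,\end{cases}\tag{7}$$
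then $v\le\frac34$ in $B_2\times(-6T,-5T)$.

*Proof.* Set
$$k_j=\tfrac34-2^{-j-2},\quad \rho_j=2+2^{-j},\quad t_j=-(6+2^{1-j})T,\quad I_j=(t_j,-5T).$$
Let $g_j=(z-k_j)_+$ and $N_j(t)=\|g_j(t)\|^p_{W^{1,p}(B_{\rho_j})}$. Define
$$Y_j=\sup_{I_j}\int_{B_{\rho_j}}g_j^2+\int_{I_j}N_j,\qquad \mu_j(t)=\big|\{v(t)>k_{j+1}\}\cap B_{\rho_j}\big|.$$
On the last set, $g_j>2^{-j-3}$. Chebyshev's inequality and the embedding $W^{1,p}\subset L^{pn/(n-1)}$ give
$$\mu_j\le C4^jY_j,\qquad \mu_j^{1-1/n}\le C2^{pj}N_j.\tag{8}$$
Hence $2^{pj}\int_{I_j}\mu_j\le Cb^jY_j^{1+1/n}$.

Choose $t^*\in(t_j,t_{j+1})$, admissible in (4), with $N_j(t^*)\le2^jY_j/T$. Apply (4) from time $t^*$ at level $k_{j+1}$, with a cutoff between $B_{\rho_{j+1}}$ and $B_{\rho_j}$. This gives
$$Y_{j+1}\le C(1+\Lambda)\mu_j(t^*)+Cb^jY_j^{1+1/n}.\tag{9}$$
The Sobolev inequality with exponent $np/(n-p)$, or Trudinger's exponential inequality, gives
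$$\mu_j(t^*)\le\begin{cases}C(b^jY_j/T)^{n/(n-p)},&p<n,\\ C\exp\big(-c'(b^jY_j/T)^{-1/(n-1)}\big),&p=n.\end{cases}$$

We prove $Y_j\le b^{-nj}Y$ by induction. The case $j=0$ is (6). Assuming it for $j$, the last term of (9) is at most $Cc^{1/n}b^{-nj}Y$.

If $p<n$, the first term of (9) is at most $Cc\,b^{-nj}Y$, by (7) and $n-1\ge n-p$.

If $p=n$, put $X=(T/Y)^{1/(n-1)}$ and require $2c\le c'$. By (7), $e^{-cX}\le c^2$. The first term is then at most
$$C(1+\Lambda)e^{-cX}e^{-cb^jX}\le CcY\,c^{2b^j}\le Cc\,b^{-nj}Y$$
for small $c$.

In both cases a small $c$ closes the induction. Thus $Y_j\to0$. $\square$

The next lemma is standard (compare [GLU]).

**Lemma 3.** There is $\tau\in(0,1)$, independent of $\Lambda$, with the following property. Let $0<\delta\le1$ and $T=\tau\delta^{2-p}$. If $v\le\frac34$ in $B_2\times(-6T,-5T)$, then $v\le4-\delta$ in $B_1\times(-T,T)$.

*Proof.* Choose an admissible $t_1\in(-6T,-5T)$. Set $k_j=4-\delta(1+2^{-j})$, $\rho_j=1+2^{-j}$ and
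$$X_j=\delta^{p-2}\big|\{v>k_j\}\cap(B_{\rho_j}\times(t_1,T))\big|.$$
The initial term in (4) vanishes. So $g=(v-k_j)_+\le2\delta$ satisfies
$$\sup_t\int_{B_{\rho_{j+1}}}g^2+\int_{t_1}^T\|g\|^p_{W^{1,p}(B_{\rho_{j+1}})}\,dt\le C2^{pj}\delta^2X_j.$$
On $\{v>k_{j+1}\}$ we have $g>2^{-j-1}\delta$. Arguing as in (8) gives $X_{j+1}\le Cb^jX_j^{1+1/n}$. Since $X_0\le C\tau$, we get $X_j\to0$ for small $\tau$. $\square$

We fix this $\tau$ from now on.

## 4. Proof of Theorem 1 for $p>p_*$

**Proposition 4.** There are $c_0,c_1\in(0,1)$ and $L>1$ with the following property. Put
$$\delta=c_0(1+\Lambda)^{-1/\sigma}\ \ (p<n),\qquad \delta=\frac{c_0}{\log(e+\Lambda)}\ \ (p=n),\qquad T=\tau\delta^{2-p}.$$
If $v$ is a normalised solution in $B_L\times(-LT,LT)$, then either $v\ge c_1\delta$ throughout $B_1\times(-T,T)$, or $v\le4-\delta$ throughout this cylinder.

*Proof.* Assume the first alternative fails. For $5\le k\le8$, put
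$$P_k=B_k\times(-8T,(k-10)T),\qquad \langle f\rangle_k=\frac1T\iint_{P_k}f.$$
Let $W=1+z/\delta$ and $\epsilon=1/(2n)$. Note that $\epsilon<p-1$.

Let $\phi_k$ be a cutoff equal to $1$ on $P_{k-1}$ and vanishing on the side and top of $P_k$, with $|D\phi_k|+T|\partial_t\phi_k|\le C$. Use (5) with $\psi(z)=(z+\delta)^{-\beta}-(1+\delta)^{-\beta}$, where $0<\beta\le\epsilon$. For $\zeta=\phi_k^N$, Young's inequality gives
$$\langle W^{-1-\beta}|DW|^p\zeta^p\rangle_k\le C\langle W^{p-1-\beta}|D\zeta|^p\rangle_k+C\langle W\rangle_k,\tag{10}$$
with $C$ depending also on $\beta$ and $N$.

*Step 1.* We claim that
$$\langle W+W^{p-1+\epsilon}\rangle_7\le C.\tag{11}$$
For $p=2$ this is (W2), so let $p\ne2$.

For $s\in(-8T,-2T)$ and $|t|<T$, define $m$ by $c_*m^{2-p}=t-s$. Then $C^{-1}\delta\le m\le C\delta$. Suppose the mean of $z(s)$ over $K_8$ exceeds $C\delta$. For each such $t$, some truncation $\min\{z,k\}$ then has mean exactly $m$ at time $s$. By (W1), $z(t)\ge cm$ in $K_8$. For small $c_1$ this is the first alternative. Therefore
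$$\sup_{-8T<s<-2T}\int_{B_8}W(s)\le C.$$

Put $g=W^{(p-1-\epsilon)/p}\phi_8^N$. At each time, the Hölder and Sobolev inequalities give
$$\int g^pW^{1/n}\le\|g\|_{pn/(n-1)}^p\Big(\int_{B_8}W\Big)^{1/n}\le C\int|Dg|^p.$$
Let $I=\langle W^{p-1+\epsilon}\phi_8^{Np}\rangle_8$ and $\vartheta=\frac{p-1-\epsilon}{p-1+\epsilon}<1$. Fix $N$ with $N-1\ge N\vartheta$. By (10) and Hölder's inequality,
$$I\le C+C\langle W^{p-1-\epsilon}\phi_8^{(N-1)p}\rangle_8\le C+CI^\vartheta.$$
Since $I$ is finite, (11) follows.

*Step 2.* Take $\beta=\epsilon/p$. By (10), (11) and Young's inequality,
$$\langle|DW|^{p-1}\rangle_6\le\langle W^{-1-\beta}|DW|^p\rangle_6+\langle W^{(1+\beta)(p-1)}\rangle_6\le C.$$
Since $T\delta^{p-1}=\tau\delta$, we obtain
$$\iint_{P_6}\big(|Dz|^{p-1}+z^{p-1}+z/T\big)\le C\delta.$$
Now use (5) with $\psi(z)=1-z$, for which $z/2\le\Psi(z)\le z$. It gives
$$\sup_{-8T<t<-5T}\int_{B_5}z+\iint_{P_5}|Dz|^p\le C\delta.$$
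Thus (6) holds with $Y=C\delta$, where $C$ does not depend on $c_0$.

*Step 3.* Here $Y/T$ is a constant multiple of $\delta^{p-1}$, and $(p-1)n/(n-p)=1+\sigma$ when $p<n$. So (7) reduces to $(1+\Lambda)\delta^\sigma\le c$ if $p<n$, and to $(1+\Lambda)e^{-c/\delta}\le c\delta$ if $p=n$. Both hold for small $c_0$. Lemmas 2 and 3 give the second alternative. $\square$

**Rescaling.** Put
$$Q(r,d)=B_r\times(-d^{2-p}r^p,\,d^{2-p}r^p).$$
Let $\delta(\omega)$ be the number in Proposition 4 for $\Lambda=4\nu/\omega$, and let $d(\omega)=\omega\delta(\omega)$. We claim that, for some $\lambda,c\in(0,\frac12)$,
$$\operatorname*{osc}_{Q(r,d(\omega))}u\le\omega\quad\Longrightarrow\quad\operatorname*{osc}_{Q(\lambda r,d(\omega))}u\le(1-c\,\delta(\omega))\,\omega.\tag{12}$$

We may assume that the oscillation exceeds $\omega/2$. Replacing $(u,\chi,F)$ by $(-u,1-\chi,-F)$ if necessary, we may also assume that $\mu=\sup_{Q(r,d(\omega))}u\ge\omega/4$. Then
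$$v(x,t)=\frac4\omega\Big(\mu-u\big(\rho x,(\omega/4)^{2-p}\rho^pt\big)\Big)\tag{13}$$
is a normalised solution with $v_*=4\mu/\omega$ and $\Lambda=4\nu/\omega$. Taking $\rho$ to be a small fixed multiple of $r$, Proposition 4 gives (12).

**Iteration.** Put $\omega_0=M$, $\omega_{j+1}=(1-c\delta(\omega_j))\omega_j$ and $d_j=d(\omega_j)$. Since $\omega_{j+1}\ge\omega_j/2$, the ratios $d_{j+1}/d_j$ lie in a fixed interval $[c',1]$. Hence there is a fixed $\lambda_1>0$ with $Q(\lambda_1r,d_{j+1})\subset Q(\lambda r,d_j)$.

Take the largest $r_0$ with $Q(r_0,d_0)\subset Q_R$. By induction, $\operatorname{osc}u\le\omega_j$ on $Q(\lambda_1^jr_0,d_j)$. This cylinder contains $Q_r$ whenever $j\le c\log(R/r)-C(\nu,M)$.

If $p<n$, the recursion gives
$$\omega_{j+1}^{-1/\sigma}\ge\omega_j^{-1/\sigma}+c(M+\nu)^{-1/\sigma},$$
so $\omega_j\le C(M+\nu)j^{-\sigma}$.

If $p=n$, the numbers $\ell_j=\log((eM+4\nu)/\omega_j)$ satisfy $\ell_{j+1}\ge\ell_j+c/\ell_j$. Hence $\ell_j^2\ge2cj$.

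These are the required bounds. They apply at every interior point, so $u$ has a continuous representative. $\square$

## 5. Proof of Theorem 1 for $p=p_*$

In this section
$$n-p=n(p-1),\qquad \gamma:=\frac{2-p}{p-1}=\frac p{n-p}.$$
The inequality (W1) is no longer available. We replace it by the following weaker bound together with conservation of enthalpy.

**Lemma 5.** There are $c,C,L>0$ with the following property. Let $0<m\le1$, and let $v$ be a normalised solution in $B_L\times(t-m,t+m)$. If $\int_{B_1}z(s)\ge m$ for all $s\in(t-m,t)$, then $z(t)\ge cm^C$ in $B_1$.

*Proof.* Fix $s\in(t-m,t)$. Solve the monotone equation of §2 in $K_{16}$, starting at time $s$ from $z(s)1_{B_1}$, with zero lateral values. By comparison, the solution satisfies $0\le w\le z$.

Take $\ell=cm$ with $c$ small. Since $1/(2-p)>1$, (W3.2) gives $\int_{K_2}w(s+\ell)\ge c'm$. By (W3.3), $z(s+\ell)\ge c''m$ on a cube $y+K_\rho$, where $y\in K_2$ and $\rho=cm^{1/p+1/\alpha}$.

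Apply (W3.1) repeatedly, starting from the smaller level $k=cm^{1/(2-p)}$, until the half-width of the cube lies in $[3,6)$. This takes at most $C\log(2/m)$ steps and total time at most $Ck^{2-p}$. It yields $z\ge cm^C$ in $B_1$.

The total delay from time $s$ is independent of $s$, and is at most $m/2$ for small $c$. So we can choose $s$ to make the final time equal to $t$. $\square$

**Proposition 6.** There is $C$ with the following property. Put $T=\tau$ and $\delta=e^{-C(1+\Lambda)}$. If $v$ is a normalised solution in $B_{1/\delta}\times(-10T,10T)$, then either $v\ge\delta$ throughout $B_1\times(-T,T)$, or $v\le3$ throughout this cylinder.

*Proof.* Set
$$\varepsilon=c_2(1+\Lambda)^{-1/\gamma},\qquad m=\frac{c_3\varepsilon}{1+\Lambda}\le T,\qquad N=\lceil C_2\varepsilon^{-\gamma}\rceil,$$
with $c_2,c_3$ small and $C_2$ large.

Suppose that $\int_{B_{4^N}}z(t)\ge m$ for all $|t|<2T$. Rescale space by $4^N$ and time by $4^{Np}$. Lemma 5 gives $z\ge c(m4^{-nN})^C$ in $B_1\times(-T,T)$. Since $N\le C(1+\Lambda)$, this is the first alternative.

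Otherwise, $\int_{B_{4^N}}z<m$ on an open set of times. Choose $t_0\in(-2T,2T)$ in this set. Then $\int_{B_{4^N}}E\le4c_3\varepsilon$ near $t_0$. Put $I=(-9T,t_0)$ and
$$M_i=\int_I\int_{B_{4^i}}v,\qquad S_i=\operatorname*{ess\,sup}_{t\in I}\int_{B_{4^i}}E(t).$$
We claim that
$$S_i\le C(M_{i+1}-M_i)^{p-1}+Cc_3\varepsilon\qquad(1\le i<N).\tag{14}$$

Let $r=4^i$ and $\beta=1/(2n)$. Take any $\mu>M_{i+1}-M_i$, and put $\ell=\mu r^{-n}$ and $W=1+v/\ell$. By Jensen's inequality, the mean of $W^\vartheta$ over $(B_{4r}\setminus B_r)\times I$ is at most $C$ for $0\le\vartheta\le1$.

Use (3) with $\eta(v)=W^{-\beta}$, for which $0\le B(E)\le E$. Use a spatial cutoff supported in $B_{4r}\setminus B_r$ and equal to $1$ on $A=B_{3r}\setminus B_{2r}$. Young's inequality gives
$$\frac1\ell\int_I\int_AW^{-1-\beta}|Dv|^p\le Cr^{n-p}\ell^{p-1}+Cc_3\varepsilon=C\mu^{p-1}+Cc_3\varepsilon.$$
Also $(1+\beta)(p-1)\le1$, and
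$$r^{-1}|Dv|^{p-1}\le\ell^{-1}W^{-1-\beta}|Dv|^p+r^{-p}\ell^{p-1}W^{(1+\beta)(p-1)}.$$
Therefore $r^{-1}\int_I\int_A|F|\le C\mu^{p-1}+Cc_3\varepsilon$. Test $E_t=\operatorname{div}F$ with a cutoff between $B_{2r}$ and $B_{3r}$, and let $\mu$ decrease to $M_{i+1}-M_i$. This proves (14).

Suppose that $S_1>\varepsilon$. For small $c_3$, (14) and $M_i\le CS_i$ show that $x_i=\varepsilon+M_i$ satisfies
$$x_{i+1}\ge x_i+cx_i^{1+\gamma}\qquad(1\le i<N).$$
Such a sequence exceeds any fixed constant within $O(\varepsilon^{-\gamma})$ steps, and afterwards grows doubly exponentially. For large $C_2$ this contradicts $x_N\le C4^{nN}$.

Hence $S_1\le\varepsilon$. By (4), condition (6) holds with $Y=C\varepsilon$. Condition (7) reduces to $(1+\Lambda)\varepsilon^\gamma\le c$, which holds for small $c_2$. Lemma 2, followed by Lemma 3 with its parameter $\delta$ equal to $1$, gives $v\le3$. $\square$

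Now put $\delta(\omega)=e^{-C(1+\nu/\omega)}$ with a larger $C$. The rescaling (13) gives
$$\operatorname*{osc}_{Q(r,\omega)}u\le\omega\quad\Longrightarrow\quad\operatorname*{osc}_{Q(\delta(\omega)r,\,\omega)}u\le(1-\delta(\omega))\omega.$$
Since $p<2$, decreasing $\omega$ shrinks $Q(r,\omega)$, so this implication can be iterated.

For $0<\omega<M$, the oscillation bound falls from $M$ to $\omega$ in at most $1+\delta(\omega)^{-1}\log(M/\omega)$ steps. Each step multiplies the radius by at least $\delta(\omega)$. Consequently $\operatorname{osc}_{Q_r}u\le\omega$ whenever
$$\log(R/r)\ge\exp\big(C(\nu,M)/\omega\big).$$
This completes the proof of Theorem 1. $\square$

## 6. Proof of Theorem 2

For a radial function write $\Phi=r^{n-1}|u_r|^{p-2}u_r$, so that $\Delta_pu=r^{1-n}\Phi_r$.

### A melting ball

Let $u_0$ vanish in $B_{1/2}$, equal $1$ on $\partial B_1$, and be $p$-harmonic in between. Put $E_0=u_0+\nu1_{\{u_0>0\}}$. For a time step $\kappa>0$, solve
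$$E_{k+1}-\kappa\Delta_pu_{k+1}=E_k,\qquad E_{k+1}\in u_{k+1}+\nu H(u_{k+1}),\qquad u_{k+1}|_{\partial B_1}=1.$$
Each step is a strictly convex minimisation problem, so its solution exists and is radial.

Suppose $\Delta_pu_k\ge0$, which holds for $k=0$. Testing with $(u_k-u_{k+1})_+$ gives $u_{k+1}\ge u_k$. Hence $E_{k+1}\ge E_k$ where $u_{k+1}>0$. On $\{u_{k+1}=0\}$, the absolutely continuous function $\Phi_{k+1}$ vanishes a.e., and so does its derivative. Thus $\Delta_pu_{k+1}\ge0$.

It follows that $0\le u_k\le1$ and that $u_k$ is nondecreasing in $k$ and $r$. Also $\Phi_k\ge0$ is nondecreasing in $r$, so it is uniformly bounded away from $r=1$. This bounds $Du_k$ in $L^p_{\rm loc}$.

By Helly's theorem, the piecewise constant interpolants converge a.e. along a sequence $\kappa\to0$. Monotonicity in $r$ gives a.e. convergence of their fluxes. The limit solves the model equation, has the same monotonicity properties, and satisfies
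$$\int_0^r(E(\xi,t)-E_0(\xi))\,\xi^{n-1}d\xi=\int_0^t\Phi(r,t')\,dt'\quad\text{a.e.}\tag{15}$$

By Theorem 1, $u$ is continuous. Let $\rho(t)$ be the radius of $\{u(t)=0\}$, or $0$ if this set is empty. Inside this ball, (15) gives $E=0$. Thus $E=u+\nu1_{\{r>\rho(t)\}}$. By (15), the monotone function $\rho$ is continuous and $\rho(0+)=\frac12$. Moreover, for $t_1<t_2$,
$$\int_{t_1}^{t_2}\Phi(r,t)\,dt\ge\frac\nu n\big(\rho(t_1)^n-\rho(t_2)^n\big)\quad\text{for a.e. }r>\rho(t_1).\tag{16}$$

The ball melts in finite time. Otherwise $u(0,t)=0$ for all $t$, and Theorem 1 gives $r_0>0$ with $u(r_0,t)\le\frac12u_0(\frac34)$ for all $t\ge1$. Since $u(\frac34,t)\ge u_0(\frac34)$, the flux for $r>\frac34$ would have a positive lower bound for all $t\ge1$. This contradicts (15).

Let $t_*$ be the first zero of $\rho$. By continuity, $u(0,t_*)=0$.

### A barrier

Define
$$h(y)=\begin{cases}1+y^{(n-a)/2},&0<y\le1,\ p>p_*,\\ 2\,(\log(e/y))^{-1/\gamma},&0<y\le1,\ p=p_*,\\ 2(2-y)_+,&y\ge1,\end{cases}$$
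where $\gamma$ is as in §5. Put
$$G(y)=\int_y^\infty h(\xi)^{\frac1{p-1}}\xi^{-a-1}\,d\xi.$$

On $(0,1)$ we have $G+y|G'|\le C_3y^{1-n}h'$. For $p>p_*$ this follows from $a<n$. For $p=p_*$, both sides are comparable to $h^{1/(p-1)}y^{-n}$. Hence, for a large constant $K$,
$$G+y|G'|-K\le C_3\,y^{1-n}h'\quad\text{for a.e. }y>0.\tag{17}$$

Let $\omega(s)=A\,\Omega(s)$, where now $\Omega(s)=\exp(-\sqrt{2nKs})$ if $p=n$. The small constant $A>0$ will be chosen last, and no other constant depends on it. Put
$$d(s)=-\omega'(s)/K,\qquad U_s(x)=\omega(s)-d(s)\,G(e^s|x|).$$
For $s\ge s_0$ with $s_0$ large, $0\le-d'\le d$. With $y=e^s|x|$,
$$\Phi[U_s]=d^{p-1}e^{-(n-p)s}h(y),\qquad \Delta_pU_s=d^{p-1}e^{ps}y^{1-n}h'(y),$$
$$\partial_sU_s\le d\,(G+y|G'|-K).$$
By (17), $U_{s(t)}$ is a subsolution of $w_t=\Delta_pw$ away from $x=0$ when $\dot s=C_3^{-1}d^{p-2}e^{ps}$.

The function $U_s$ vanishes at radius $e^{-s}\bar y(s)$, where $G(\bar y)=\omega/d$. The function $\bar y$ is independent of $A$ and decreases to $0$. Increase $s_0$ so that $\bar y\le\frac12$ and $e^{-s_0}<\frac14$. We claim that
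$$d\,h(\bar y)\le CA\,\bar y^{\,n}.\tag{18}$$

- If $p_*<p<n$, then $\omega/d=Ks/\sigma$. So $\bar y^n\ge cs^{-n/a}=cs^{-1-\sigma}\ge cd/A$.
- If $p=n$, then $\log(1/\bar y)\le\omega/d=\sqrt{2Ks/n}$. So $\bar y^n\ge\Omega(s)\ge cd/A$.
- If $p=p_*$, then $\omega/d=Ks\log s$, so $\log(e/\bar y)\le C\log s$. On $(0,\frac12]$, $G$ is comparable to $h^{1+\gamma}y^{-n}$. Thus $d\,h(\bar y)\bar y^{-n}\le C\omega\,h(\bar y)^{-\gamma}\le CA$.

### The induction

Put $s_j=s_0+j$ and $\rho_j=e^{-s_j}\bar y(s_j)$. Choose $t_j<t_*$ with $\rho(t_j)=\rho_{j+1}$. We show that, for small $A$,
$$u(\cdot,t_j)\ge U_{s_j}\quad\text{in }B_{3/4}\setminus\{0\}.\tag{19}$$
For $j=0$ it suffices that $\omega(s_0)\le u(\rho_0,t_0)$, and the right side is positive.

Assume (19) for $j$. In what follows, $s=s_{j+1}$, and $d,\bar y,\omega$ are evaluated there. The time $\tau_j$ that the barrier needs to pass from $s_j$ to $s_{j+1}$ satisfies $\tau_j\le Cd^{2-p}e^{-ps}$.

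*Slow melting: $t_{j+1}-t_j\ge\tau_j$.* After time $t_j$, the equation $u_t=\Delta_pu$ holds in the annulus $\rho_{j+1}<|x|<\frac34$. During the passage, the barrier is nonpositive on and inside the inner sphere. On the outer sphere it is at most $\omega(s_0)\le u$. Comparison and monotonicity in time give (19) for $j+1$.

*Fast melting: $t_{j+1}-t_j<\tau_j$.* We have $\rho_{j+2}\le\rho_{j+1}/e$. Use (16), the monotonicity of $\Phi$ in $r$, and (18). They give a time $t\in(t_j,t_{j+1})$ at which, for a.e. $r>\rho_{j+1}$,
$$\Phi(r,t)\ge\frac{c\nu\rho_{j+1}^n}{\tau_j}\ge\frac{c\nu}{A}\,h(\bar y)\,d^{p-1}e^{-(n-p)s}.\tag{20}$$

If $p>p_*$, then $h\le2h(\bar y)$ everywhere. For small $A$, (20) gives $u_r\ge\partial_rU_s$ for $r>\rho_{j+1}$. Hence $u(t)\ge U_s$.

If $p=p_*$, the same argument works for $r\le2\rho_{j+1}$, because $h(2\bar y)\le Ch(\bar y)$. Integrating (20) over $(\rho_{j+1},2\rho_{j+1})$ also gives
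$$u(2\rho_{j+1},t)\ge c(\nu/A)^{\frac1{p-1}}\,d\,G(\bar y)\ge\omega$$
for small $A$. Since $u$ is nondecreasing in $r$, again $u(t)\ge U_s$.

Monotonicity in time now completes the induction.

By (19), $u(x,t_*)\ge A\,\Omega(s_j)$ for $2e^{-s_j}\le|x|<\frac34$ and every $j$. The ratio $\Omega(s+2)/\Omega(s)$ is bounded below, so Theorem 2 follows. $\square$

## 7. Proof of Theorem 3

Put $\omega=\nu(n-q)/q$. For $t<0$ and $r=|x|$, let $w=(k|t|)^{1/(2-p)}r^{-q}$. Then $u=\omega-w$ for $r>\rho(t)$ and $u=0$ otherwise, where $\rho^p=k|t|\omega^{p-2}$. Take $\chi=1_{\{u>0\}}$.

For $r>\rho(t)$, the identity $w^{2-p}=k|t|r^{-p}$ gives
$$u_r^{p-1}=\Big(\frac{qw}r\Big)^{p-1}=\frac{rw}{(2-p)(n-q)|t|}.$$
Therefore
$$\Delta_pu=\frac{w}{(2-p)|t|}=u_t.$$
On the interface we have $w=\omega$, so
$$u_r^{p-1}=\frac{\nu\rho}{p|t|}=-\nu\rho'.$$
This is the Stefan condition. Thus (1) holds in distributions for $t<0$. It holds trivially for $t>0$, where $u=\omega$.

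For every $t<0$,
$$|Du|\le q\omega/|x|\in L^p_{\rm loc}(\mathbb R^n).$$
Moreover, $u+\nu\chi\to\omega+\nu$ in $L^1_{\rm loc}$ as $t\uparrow0$. Hence $u$ is a solution across $t=0$.

Every neighbourhood of the origin contains a nonempty open set where $u=0$ and another where $u=\omega>0$. $\square$
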